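\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}

\title{$C^0$ Rigidity for Symplectic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the codimension two case of Gromov's approximation problem for isosymplectic embeddings of closed manifolds.
In codimension at least four, every formal solution is a uniform limit of genuine ones.
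We show that in codimension two a uniform limit has nonnegative symplectic volume form wherever it is differentiable.
Hence isosymplectic embeddings are nowhere dense, and approximation fails in every formal class.
For surfaces in four-manifolds we determine all smooth embeddings in the closure.
The proof bounds a min-max invariant of the hypersurface using holomorphic disks on a small Lagrangian torus which links it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A basic test of rigidity for a class of embeddings is to ask what its uniform limits look like.
The Eliashberg--Gromov theorem gives one extreme: a diffeomorphism which is a uniform limit of symplectomorphisms is a symplectomorphism.
Gromov's approximation theorem gives the other.

To recall it, let $(S,\sigma)$ and $(M,\omega)$ be symplectic manifolds.
An embedding $f\colon S\to M$ is \textbf{isosymplectic} if $f^*\omega=\sigma$.
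It is \textbf{formally isosymplectic} if $f^*[\omega]=[\sigma]$ and $df$ is homotopic, through injective bundle maps over $f$, to one which pulls $\omega$ back to $\sigma$.
If $S$ is closed and the codimension is at least four, then every formally isosymplectic embedding is a uniform limit of isosymplectic embeddings \cite[\S 3.4.2]{PDR}, \cite[Theorem 12.1.1]{EM}.

Table \ref{tab:related} collects the related results for closed domains.
There \textbf{dense} means that every formal solution can be approximated, and \textbf{rigid} means that smooth limits stay in the class.

\begin{table}[ht]
\centering
\begin{tabular}{l|cc}
\toprule
Class of maps & Answer & \\
\midrule
Symplectomorphisms & rigid & \cite{Eli,PDR}\\
Lagrangian embeddings & rigid & \cite{LS,Nak}\\
Subcritical isotropic embeddings & dense & \cite{PDR,EM}\\
Isosymplectic embeddings, codimension $\geq 4$ & dense & \cite{PDR,EM}\\
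Isosymplectic immersions, codimension $2$ & dense & \cite{PDR,EM}\\
Contact submanifolds, codimension $2$, $\dim M\geq 5$ & dense & \cite{HoHu}, cf.\ \cite{CPP}\\
\bottomrule
\end{tabular}
\caption{Related work on uniform approximation}
\label{tab:related}
\end{table}

The table omits isosymplectic embeddings of codimension two.
Holomorphic curves give well known global obstructions to their existence.
Those obstructions say nothing about an embedding which is already isotopic to an isosymplectic one, and to our knowledge the approximation problem for such embeddings has remained open.
The closest result is due to Buhovsky and Opshtein \cite[Theorem 3 and Proposition 6]{BO}.
They prove rigidity in codimension two when the embeddings are restrictions of a uniformly convergent sequence of \emph{ambient} symplectic maps.
Without the ambient maps their conclusion is false, since a hypersurface can be twisted in its normal direction to change the induced form.

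\subsection{Main Results}

Throughout, $(M,\omega)$ is a closed symplectic manifold of dimension $2n\geq 4$, and $S$ is a closed connected oriented manifold of dimension $2n-2$.
We call a smooth embedding $f\colon S\to M$ \textbf{symplectic} if $f^*\omega^{n-1}>0$.
Symplectic forms on $S$ are assumed to induce its orientation.
Our main theorem says that the sign of $f^*\omega^{n-1}$ survives uniform limits.

\begin{theorem}\label{thm:main}
Let $f_k\colon S\to M$ be symplectic embeddings which converge uniformly to an injective map $f$.
Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item the $f_k$ are isosymplectic for a fixed symplectic form $\sigma$ on $S$;
\item $\dim M\leq 6$;
\item the group $\omega(f_*\pi_2(S))\subset\R$ is discrete, as happens when $[\omega]$ is rational.
\end{enumerate}
Then
$$(df_x)^*\omega^{n-1}\geq 0$$
at every point $x\in S$ where $f$ is differentiable.
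\end{theorem}

Case (a) is the setting of Gromov's theorem, and there we need no assumption on $M$, $S$, or the dimension.
Since a small isotopy can flip a tangent space, the approximation problem has a negative answer in every formal class.

\begin{corollary}\label{cor:nowhere}
Fix a symplectic form $\sigma$ on $S$.
Every smooth embedding $S\to M$ can be moved, by an isotopy of $M$ supported in an arbitrarily small ball, to an embedding which is not a uniform limit of isosymplectic embeddings.
In particular, isosymplectic embeddings are nowhere dense in $C^0(S,M)$.
If $\dim M\leq 6$ or $[\omega]$ is rational, the same statements hold for symplectic embeddings.
\end{corollary}

In dimension four the sign is the only constraint.

\begin{theorem}\label{thm:four}
Let $\dim M=4$, and let $f\colon S\to M$ be a smooth embedding with $\int_S f^*\omega>0$.
The following are equivalent:
\begin{enumerate}[label=(\alph*)]
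\item $f$ is a uniform limit of symplectic embeddings;
\item $f^*\omega\geq 0$ everywhere;
\item $f$ is a $C^\infty$ limit of symplectic embeddings;
\item for every area form $\sigma$ with $\int_S\sigma=\int_S f^*\omega$ and every $0<\alpha<\frac12$, the map $f$ is a $C^{0,\alpha}$ limit of isosymplectic embeddings of $(S,\sigma)$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $M=T^2\times T^2$ with its standard form, and let $g\colon T^2\to T^2$ be smooth and null-homotopic.
The graph $f=(\mathrm{id},g)$ is always isotopic to a symplectic embedding, and $f^*\omega=(1+\det Dg)\,dx\wedge dy$.
So $f$ is a uniform limit of symplectic embeddings exactly when $\det Dg\geq -1$ everywhere.
The approximating tori need not be graphs, and no bound on their derivatives is assumed.
\end{example}

The proof also allows the topology of the hypersurfaces to vary.
This shows that Donaldson's inequality \cite{Don} for sections of a line bundle passes to uniform limits.

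\begin{corollary}\label{cor:sections}
Assume that $[\omega]$ is rational, and fix a compatible almost complex structure on $M$.
Let $s_k$ be smooth sections of a Hermitian line bundle with $|\bar\partial s_k|<|\partial s_k|$ on $s_k^{-1}(0)$.
If $s_k\to s$ uniformly, then $|\bar\partial s|\leq|\partial s|$ at every zero of $s$ where $s$ is differentiable.
\end{corollary}

\subsection{Motivation and Remarks}

The conclusion of Theorem \ref{thm:main} is pointwise, but it has no proof which is local on $S$.

\begin{remark}[Closedness is needed]
On the closed unit disk, with $z=x+iy$, consider the embeddings
$$f_\epsilon(z)=\big(\bar z,\;2\epsilon\sqrt{x+2}\,e^{iy/\epsilon^2}\big)\in\C^2.$$
The first component pulls the area form back to $-dx\wedge dy$, and the second pulls it back to $2\,dx\wedge dy$.
So $f_\epsilon$ is isosymplectic, although it converges uniformly to the anti-symplectic disk $(\bar z,0)$.
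By Table \ref{tab:related}, the theorem also fails for immersions of closed manifolds.
\end{remark}

\begin{remark}[Methods]
We place a small Lagrangian torus around a reversed piece of the limit.
Its meridian bounds a holomorphic disk which has negative intersection number with the approximating hypersurfaces.
If this disk persists as we make the hypersurface holomorphic, then a small sphere must bubble off inside the hypersurface, and each hypothesis of Theorem \ref{thm:main} excludes such spheres.

The use of least area disks on a Lagrangian torus goes back to Gromov \cite{Gro85}, Eliashberg--Polterovich \cite{EP}, and Chekanov \cite{Che}.
The min-max form of our invariant is modelled on the capacities of McDuff--Siegel \cite{McS}.
The constructions in Section \ref{sec:flex} are Nash's twist \cite{Nash}, in the symplectic form due to Gromov \cite{PDR,EM}, and Gompf's perturbation \cite[Lemma 1.6]{Gompf}.
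The new part of Theorem \ref{thm:four} is that (a) implies (b).
\end{remark}

\begin{remark}[Scope]\label{rem:scope}
We do not prove Theorem \ref{thm:main} for arbitrary symplectic embeddings.
The case left out is that in which $\dim M\geq 8$, the periods are not discrete, and the forms $f_k^*\omega$ vary with $k$.
It does not arise in Gromov's problem.
\end{remark}

\subsection{Paper Outline}

Section \ref{sec:def} defines an invariant $\h(Z)$ of a symplectic hypersurface $Z$ and bounds it from below.
Section \ref{sec:curves} produces the holomorphic disks which bound it from above when $Z$ passes through a chart with negative degree.
Section \ref{sec:rigid} compares the two bounds to prove Theorem \ref{thm:main} and its corollaries.
Section \ref{sec:flex} constructs the approximations for Theorem \ref{thm:four}, and Section \ref{sec:future} lists remaining questions.

\section{Definition and Properties}\label{sec:def}

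A \textbf{symplectic hypersurface} is a closed, possibly disconnected, symplectic submanifold $Z\subset M$ of codimension two.
We orient $Z$ by $\omega^{n-1}$ and $M$ by $\omega^n$.
Let $\mathcal J(Z)$ be the space of almost complex structures on $Z$ compatible with $\omega|_Z$.

\begin{definition}
For a symplectic hypersurface $Z$, set
$$\h(Z):=\sup_{J\in\mathcal J(Z)}\;\inf_v\int_{S^2}v^*\omega,$$
where $v$ runs over the $J$-holomorphic spheres in $Z$ whose intersection number with $Z$ in $M$ is negative.
The infimum of the empty set is $\infty$.
\end{definition}

\begin{proposition}\label{prop:lower}
The invariant $\h$ has the following lower bounds.
\begin{enumerate}[label=(\alph*)]
\item \textit{fixed form:} For each symplectic form $\sigma$ on $S$ there is $c>0$ such that $\h(g(S))\geq c$ for all isosymplectic embeddings $g$ of $(S,\sigma)$.
\item \textit{dimension four:} If $\dim S=4$ and $a\in H^2(S;\R)$, there is $c>0$ such that $\h(g(S))\geq c$ for all symplectic embeddings $g$ with $g^*[\omega]=a$.
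\item \textit{discrete periods:} If the area of every sphere in $Z$ lies in $c\Z$, with $c>0$, then $\h(Z)\geq c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (c) holds because nonconstant holomorphic spheres have positive area.
For (a), fix one compatible $J$ on $(S,\sigma)$ and push it forward by $g$.
The areas of its nonconstant holomorphic spheres have a positive lower bound \cite[Proposition 4.1.4]{MS}.

For (b), choose a generic $J$ compatible with $g^*\omega$, and let $A\in H_2(S)$ be the class of a simple $J$-holomorphic sphere.
Every nonconstant sphere covers a simple one, so it suffices to bound $a(A)$ from below.
In this proof, intersection numbers and Chern classes are those of $S$.
The moduli space of such spheres has dimension $2c_1(A)-2$, so $c_1(A)\geq 1$.
The adjunction inequality \cite[Theorem 2.6.4]{MS} gives
\begin{equation}\label{eq:adj}
A^2\geq c_1(A)-2\geq -1,
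\end{equation}
and equality in the first inequality means that the sphere is embedded.
We show that if $a(A)\leq 1$, then modulo torsion $A$ lies in a finite set depending only on $S$ and $a$.
Since $a(A)>0$, this proves (b).

\textbf{Case 1:} $b^+(S)=1$.
We have $a^2>0$, so the intersection form is negative definite on the kernel of $a$.
The conditions $A^2\geq -1$ and $0\leq a(A)\leq 1$ therefore define a bounded subset of $H_2(S;\R)$.

\textbf{Case 2:} $b^+(S)>1$.
Let $K$ be the Poincar\'e dual of the canonical class of $g^*\omega$.
By Taubes \cite{T1,T2}, $K$ is a Seiberg--Witten basic class, and for generic $J$ it is represented by a possibly empty sum of $J$-holomorphic curves with positive multiplicities.
Since $K\cdot A<0$, positivity of intersections forces our sphere to be one of these curves and to have $A^2<0$.
By \eqref{eq:adj}, it is an embedded sphere with $A^2=-1$ and $K\cdot A=-1$.

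The reflection $x\mapsto x+2(x\cdot A)A$ is then induced by an orientation-preserving diffeomorphism of $S$, and it sends $K$ to $K-2A$.
The basic classes form a finite set which depends only on the oriented smooth manifold \cite{Wit}.
Thus $2A$ belongs to the finite set of differences of basic classes.
\end{proof}

The upper bound concerns the way in which $Z$ crosses a Darboux ball.

\begin{definition}\label{def:chart}
Put $\Lambda=\sqrt n+10$.
A \textbf{test chart of scale $r$} is a symplectic embedding into $M$ of a neighborhood of the closed ball $\overline B$, where $B=\{z\in\C^n: |z|<\Lambda r\}$.
We identify $\overline B$ with its image and set
\begin{align*}
W&=\{z\in\overline B:|z_n|\geq r/4\},\\
L&=\{|z_1|=\cdots=|z_n|=r\},\\
D&=\{(r,\dots,r,w):|w|\leq r\}.
\end{align*}
Here $L\subset W$ is a Lagrangian torus, and $D$ is a complex disk with boundary on $L$.
The \textbf{degree} in the chart of a hypersurface $Z\subset M\setminus W$ is the intersection number $D\cdot Z$.
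The degree of a continuous map $S\to M\setminus W$ is defined in the same way, and it is invariant under homotopy in $M\setminus W$.
\end{definition}

\begin{theorem}\label{thm:upper}
Suppose that a symplectic hypersurface $Z$ is disjoint from $W$ and has negative degree in a test chart of scale $r$.
Then $\h(Z)\leq\pi r^2/4$.
\end{theorem}

\section{Existence of Curves}\label{sec:curves}

In this section we fix a test chart and prove Theorem \ref{thm:upper}.
Let $\mathcal J_W$ be the space of $\omega$-compatible almost complex structures on $M$ which are standard on $W$.
We have no control over such a structure in the tube $\{|z_n|<r/4\}$.
Nevertheless, we will see that curves of small area cannot bubble along $L$, and hence that the class of $D$ is always represented.

\subsection{Area Estimates}

\begin{lemma}\label{lem:area}
Let $J\in\mathcal J_W$, and let $u\colon\Sigma\to M$ be a nonconstant $J$-holomorphic map of area at most $\pi r^2$.
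\begin{enumerate}[label=(\alph*)]
\item If $\Sigma$ is a sphere, then the image of $u$ is disjoint from $L$.
\item If $\Sigma$ is a disk and $u(\partial\Sigma)\subset L$, then $u$ has area at least $\frac34\pi r^2$.
\item If $u$ is as in (b) and $J$ is standard on all of $\overline B$, then $u(\Sigma)\subset B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), suppose that $u$ meets $L$.
Set $V=\{z\in B:|z_n|>r/2\}$ in parts (a) and (b), and set $V=B$ in part (c).
Let $\Sigma_0$ be the component of $u^{-1}(V)$ which contains $\partial\Sigma$ or, in part (a), a chosen point of $u^{-1}(L)$.

\textbf{Step 1.}
We claim that $|u|<(\sqrt n+9)r$ on $\Sigma_0$.
The torus $L$ lies on the sphere $|z|=\sqrt n\,r$.
If the claim fails, then by connectedness $u(\Sigma_0)$ contains points $x_1,\dots,x_{18}$ with $|x_j|=(\sqrt n+j/2)r$.
The open balls of radius $r/4$ about these points are pairwise disjoint, they miss $L$, and $J$ is standard on each of them.
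So $u$ restricts to a proper holomorphic curve in each ball, passing through its center.
Lelong's inequality gives area at least $\pi r^2/16$ in each ball.
The total exceeds $\pi r^2$, a contradiction.

In particular $u(\overline{\Sigma_0})\subset B$.
In part (c) this makes $\Sigma_0$ both open and closed, which proves (c).

\textbf{Step 2.}
In parts (a) and (b), let $w=z_n\circ u$.
This function is holomorphic on $\Sigma_0$ and continuous on $\overline{\Sigma_0}$, and Step 1 shows that $|w|=r/2$ on $\overline{\Sigma_0}\setminus\Sigma_0$.

Suppose first that $w$ is constant.
Then $|w|=r$, so $\Sigma_0=\Sigma$ and $u$ is a holomorphic map to $\C^n$.
This is impossible for a nonconstant sphere.
For a disk with boundary on $L$, Stokes' theorem shows that the area is a positive integer multiple of $\pi r^2$.

Now suppose that $w$ is nonconstant.
The maximum of $|w|$ on $\overline{\Sigma_0}$ is at least $r$, so it is attained in $\Sigma_0$, and by the maximum principle it is attained only on $\partial\Sigma$.
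This rules out the sphere and proves (a).
For the disk, $w$ maps $\Sigma_0\setminus\partial\Sigma$ properly to the annulus $\{r/2<|w|<r\}$.
Being also open, this map is onto.
The other coordinates contribute nonnegative area, so the area of $u$ is at least $\frac34\pi r^2$, the area of the annulus.
\end{proof}

Let $\beta=[D]\in H_2(M,L;\Z)$.
This class has area $\pi r^2$ and Maslov index $2$.
We write $\overline{\mathcal M}_1(\beta;J)$ for the space of stable $J$-holomorphic disks in class $\beta$ with one boundary marked point.

\begin{lemma}\label{lem:onedisk}
For $J\in\mathcal J_W$, every element of $\overline{\mathcal M}_1(\beta;J)$ has exactly one disk component, and this component is nonconstant.
\end{lemma}

\begin{proof}
Every component has area at most $\pi r^2$.
A constant disk component cannot carry an interior node.
Indeed, by stability the tree of spheres attached there would contain a nonconstant sphere, and a nonconstant sphere nearest to the node would meet $L$, contrary to Lemma \ref{lem:area}(a).

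Stability now requires a constant disk to have three boundary special points, at least two of which are nodes.
So a lone disk component is nonconstant, and so is every leaf of the tree of disk components.
If there were more than one disk, this tree would have two leaves.
By Lemma \ref{lem:area}(b) their total area would be at least $\frac32\pi r^2$, which is too large.
\end{proof}

\subsection{Persistence of the Meridian Disk}

Sphere bubbles may occur, and we make no positivity assumption on $M$.
We therefore use the following form of the invariance of disk counts.

\begin{theorem}[Fukaya--Oh--Ohta--Ono \cite{FOOO1,FOOO2}]\label{thm:fooo}
Let $L$ be a closed connected spin Lagrangian in a closed symplectic manifold $M$, and let $\beta\in H_2(M,L;\Z)$ have Maslov index $2$.
Let $\{J_t\}_{t\in[0,1]}$ be a smooth path of compatible almost complex structures.
Suppose that
\begin{enumerate}[label=(\roman*)]
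\item no element of any $\overline{\mathcal M}_1(\beta;J_t)$ has a boundary node;
\item $\overline{\mathcal M}_1(\beta;J_0)$ consists of regular embedded disks with smooth domain, and its evaluation map to $L$ is a diffeomorphism.
\end{enumerate}
Then $\overline{\mathcal M}_1(\beta;J_1)$ is nonempty.
\end{theorem}

This is a special case of their construction, as follows.
By \cite[\S 2]{FOOO1}, the parametrized moduli space has an oriented Kuranishi structure of dimension $n+1$ with a smooth evaluation map to $L$.
Its boundary consists of the fibers over $t=0,1$ and the curves with a boundary node.
Under (i), Stokes' theorem for Kuranishi structures \cite{FOOO2} shows that the evaluation maps at $t=0$ and $t=1$ have the same virtual degree.
By (ii) this degree is $\pm1$, while an empty moduli space has degree $0$.
See \cite{HH} for a treatment by global Kuranishi charts.

\begin{proposition}\label{prop:exist}
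The space $\overline{\mathcal M}_1(\beta;J)$ is nonempty for every $J\in\mathcal J_W$.
\end{proposition}

\begin{proof}
Choose $J_0\in\mathcal J_W$ which is standard on all of $\overline B$, and put $J_1=J$.
Interpolate linearly between the metrics $\omega(\cdot,J_0\cdot)$ and $\omega(\cdot,J_1\cdot)$ and take polar decompositions.
This gives a smooth path $J_t$ in $\mathcal J_W$.
Condition (i) of Theorem \ref{thm:fooo} holds by Lemma \ref{lem:onedisk}.

To check (ii), consider an element of $\overline{\mathcal M}_1(\beta;J_0)$.
Its disk component $u$ lies in $B$ by Lemma \ref{lem:area}(c), so the area of $u$ is a positive integer multiple of $\pi r^2$.
Hence there are no sphere components.
The coordinates of $u$ are $r$ times finite Blaschke products, and their degrees are $0,\dots,0,1$ because $u$ has boundary class $\partial\beta$.
Thus
$$u=(c_1,\dots,c_{n-1},r\varphi),\qquad |c_j|=r,$$
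where $\varphi$ is an automorphism of the unit disk.
Conversely, all such maps represent $\beta$.

The linearized problem at $u$ splits into rank one Riemann--Hilbert problems with Maslov indices $0,\dots,0,2$, so it is surjective.
Finally, evaluation at the marked point identifies these disks, modulo reparametrization, with $L$.
\end{proof}

\begin{remark}
When $[\omega]$ is rational, our applications do not need virtual techniques.
There are then arbitrarily small $r$ for which all periods of $\omega$ lie in $\pi r^2\Z$.
For such $r$, the class $\beta$ has the least positive area of any disk or sphere.
No bubbling can occur, and the classical count modulo two proves Proposition \ref{prop:exist}.
\end{remark}

\subsection{The Upper Bound}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $J_Z\in\mathcal J(Z)$ be arbitrary.
Extend it to $TM|_Z=TZ\oplus TZ^\omega$ by a compatible complex structure on the second summand.
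The compact sets $Z$ and $W$ are disjoint, so this extends further to some $J\in\mathcal J_W$.
The hypersurface $Z$ is $J$-complex.

By Proposition \ref{prop:exist} and Lemma \ref{lem:onedisk}, the class $\beta$ is represented by one nonconstant $J$-holomorphic disk $u$ together with nonconstant spheres $v_1,\dots,v_m$, where $m\geq 0$.
Therefore
$$u\cdot Z+\sum_{i=1}^m v_i\cdot Z=D\cdot Z<0.$$
A connected $J$-holomorphic curve which is not contained in $Z$, and whose boundary misses $Z$, has nonnegative intersection number with $Z$ \cite[Proposition 7.1]{CM}.
The disk $u$ is such a curve, since its boundary lies on $L$.
So some $v_i$ is contained in $Z$ and has $v_i\cdot Z<0$.
This sphere is $J_Z$-holomorphic, and by Lemma \ref{lem:area}(b) its area is at most
$$\pi r^2-\tfrac34\pi r^2=\tfrac14\pi r^2.$$
Taking the supremum over $J_Z$ finishes the proof.
\end{proof}

\section{Rigidity of Limits}\label{sec:rigid}

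We now combine the two bounds.
In each application, a point with the wrong sign gives test charts of negative degree at all small scales.
We choose the scale first and then pass far enough along the approximating sequence.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $k$ the map $f_k$ is homotopic to $f$.
Hence Proposition \ref{prop:lower} gives a constant $c>0$ with
\begin{equation}\label{eq:lower}
\h(f_k(S))\geq c\quad\text{for all large }k.
\end{equation}
Here, when $\dim M=4$, we use part (c) of the proposition and the fact that $\pi_2(S)$ is cyclic.

Suppose that $(df_x)^*\omega^{n-1}<0$.
Then $df_x$ is injective and its image is a symplectic subspace.
Choose Darboux coordinates $z=(z',z_n)$ centered at $f(x)$ in which this subspace is $\{z_n=0\}$.
We can choose oriented coordinates $y\in\R^{2n-2}$ centered at $x$ so that
\begin{equation}\label{eq:expand}
z'(f(y))=\rho(y)+o(|y|),\qquad z_n(f(y))=o(|y|),
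\end{equation}
where $\rho\colon\R^{2n-2}\to\C^{n-1}$ is an orientation-reversing linear isometry.

For small $r$, the Darboux coordinates give a test chart of scale $r$.
Since $f$ is a continuous injection of a compact space, $f^{-1}(\overline B)$ shrinks to $x$ as $r\to0$.
Also $|f(y)|\geq|y|/2$ near $x$.
So for small $r$ we have
$$f^{-1}(\overline B)\subset U:=\{|y|\leq 2\Lambda r\},$$
and both error terms in \eqref{eq:expand} are smaller than $r/4$ on $U$.
Fix such an $r$ with $\pi r^2/4<c$.

It follows that $f(S)$ misses $W$.
Moreover, $f^{-1}(D)$ is the set of points of $U$ at which $z'\circ f$ equals $p=(r,\dots,r)$.
So the degree of $f$ in the chart is the Brouwer degree of $z'\circ f|_U$ at $p$.
On $\partial U$, the linear homotopy from $z'\circ f$ to $\rho$ has norm greater than $2\Lambda r-r/4>|p|$.
Hence this degree equals that of $\rho$, which is $-1$.

For large $k$, the map $f_k$ is homotopic to $f$ within $M\setminus W$.
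The symplectic orientation of $f_k(S)$ agrees with that of $S$, so this hypersurface has degree $-1$ in the chart.
Theorem \ref{thm:upper} gives $\h(f_k(S))\leq\pi r^2/4<c$, contradicting \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nowhere}]
Let $f$ be a smooth embedding, and take a Darboux ball of any size centered at a point $f(x)$.
The group $GL^+(2n,\R)$ is connected and acts transitively on oriented subspaces of codimension two.
So there is an isotopy $\phi_t$, supported in the ball and fixing $f(x)$, such that $d\phi_1$ carries $df_x(T_xS)$ to $\{z_n=0\}$ with the reverse of its complex orientation.
Then $(\phi_1\circ f)^*\omega^{n-1}<0$ at $x$, and Theorem \ref{thm:main} shows that $\phi_1\circ f$ is not a limit.

If the closure of the set of isosymplectic embeddings had interior, that interior would contain a smooth embedding $f$.
It would then also contain $\phi_1\circ f$ for a small enough ball, which is impossible.
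The last statement follows in the same way from cases (b) and (c) of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sections}]
We begin with some linear algebra.
For a real linear map $A=\sum_j(a_jz_j+b_j\bar z_j)$ from $\C^n$ to $\C$, we have
$$\sum_j\det\frac{\partial(\operatorname{Re}A,\operatorname{Im}A)}{\partial(x_j,y_j)}=\sum_j\big(|a_j|^2-|b_j|^2\big).$$
The left side is the Poisson bracket of $\operatorname{Re}A$ and $\operatorname{Im}A$, so it is unchanged by linear symplectic changes of coordinates.
If it is nonzero, then $\ker A$ is symplectic of codimension two.
In that case $A$ preserves or reverses the orientation of $(\ker A)^\omega$ according to the sign of the bracket.

Thus $Z_k=s_k^{-1}(0)$ is a symplectic hypersurface, and its symplectic orientation agrees with its orientation as a zero set.
Since $[\omega]$ is rational, Proposition \ref{prop:lower}(c) gives $c>0$ with $\h(Z_k)\geq c$ for all $k$.

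Suppose that $|\bar\partial s|>|\partial s|$ at a zero of $s$.
In suitable Darboux coordinates and a trivialization of the bundle, $s(z)=\ell(z_n)+o(|z|)$, where $\ell\colon\C\to\C$ is an orientation-reversing real linear isomorphism.
So in test charts of small scale $r$, the section $s$ has no zeros on $W$ and has winding number $-1$ along $\partial D$.
Fix such an $r$ with $\pi r^2/4<c$.
Both properties pass to $s_k$ for large $k$, and so $Z_k$ has degree $-1$.
This contradicts Theorem \ref{thm:upper}.
\end{proof}

\section{Construction of Approximations}\label{sec:flex}

In this section we show that the induced form can be changed freely as long as it stays nondegenerate.
The methods are classical, and we give the details in order to track the H\"older exponent.
Norms of maps are taken using an embedding of $M$ in Euclidean space, and we fix $0<\alpha<\frac12$.

\begin{lemma}\label{lem:twist}
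Let $g\colon S\to M$ be a symplectic embedding, and let $U\subset S$ be a closed coordinate ball.
Let $a$ and $\theta$ be smooth functions on $U$, with $a$ supported in the interior.
Then $g$ is a $C^{0,\alpha}$ limit of embeddings $g_\epsilon$ with
$$g_\epsilon^*\omega=g^*\omega+d(a^2\,d\theta).$$
\end{lemma}

\begin{proof}
The symplectic normal bundle of $g$ is trivial near $U$.
By the symplectic neighborhood theorem, for small $\eta$ there is a symplectic embedding
$$\Psi\colon\big(U\times\{|w|<\eta\},\;g^*\omega\oplus\omega_{\C}\big)\to M$$
with $\Psi(x,0)=g(x)$, whose image meets $g(S)$ only in $g(U)$.
Define $g_\epsilon=g$ outside $U$, and on $U$ set
$$g_\epsilon(x)=\Psi\big(x,\sqrt2\,\epsilon\,a(x)e^{i\theta(x)/\epsilon^2}\big).$$
This is an embedding for small $\epsilon$.
The second component pulls the primitive $\frac12\operatorname{Im}(\bar w\,dw)$ of $\omega_{\C}$ back to $a^2\,d\theta$, which gives the formula.
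The difference $g_\epsilon-g$ is $O(\epsilon)$ in $C^0$ and $O(\epsilon^{-1})$ in $C^1$.
By interpolation it is $O(\epsilon^{1-2\alpha})$ in $C^{0,\alpha}$.
\end{proof}

\begin{proposition}\label{prop:flex}
Let $f\colon S\to M$ be a smooth embedding.
Let $\{\sigma_t\}_{t\in[0,1]}$ be a smooth path of cohomologous closed forms, such that $\sigma_0=f^*\omega$ and $\sigma_t$ is symplectic for $t>0$.
Then $f$ is a $C^\infty$ limit of symplectic embeddings and a $C^{0,\alpha}$ limit of isosymplectic embeddings of $(S,\sigma_1)$.
\end{proposition}

\begin{proof}
Write $\sigma_t=\sigma_0+d\lambda_t$, with $\lambda_t$ smooth in $t$ and $\lambda_0=0$.

\textbf{Step 1.}
Extend $\lambda_t$ to a smooth family $\widetilde\lambda_t$ on $M$ with $f^*\widetilde\lambda_t=\lambda_t$ and $\widetilde\lambda_0=0$.
For small $t$ the form $\omega+d\widetilde\lambda_t$ is symplectic.
Moser's argument gives an isotopy $\phi_t$, starting at the identity, with $\phi_t^*\omega=\omega+d\widetilde\lambda_t$.
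The embeddings $\phi_t\circ f$ induce $\sigma_t$ and converge smoothly to $f$.
This proves the first claim.

\textbf{Step 2.}
Fix a small $t_0>0$.
We claim that $\sigma_{t_0}$ is joined to $\sigma_1$ by a finite chain of symplectic forms in which consecutive forms differ by a term $d(a^2\,d\theta)$ as in Lemma \ref{lem:twist}.

Fix a finite cover of $S$ by the interiors of closed coordinate balls, and a subordinate partition of unity.
For each ball, fix a cutoff function $\chi$ which is supported in its interior and equals $1$ on the support of the corresponding partition function.
Any nonzero one-form $\lambda$ is then a sum of a fixed number of terms $u\,dx$, where $x$ is a coordinate on one of the balls, $\chi=1$ on the support of $u$, and $\|u\|_{C^1}\leq C\|\lambda\|_{C^1}$.
Here $C$ depends only on the choices just made.
With $b=2C\|\lambda\|_{C^1}$ we have
$$u\,dx=\big(\chi\sqrt{u+b}\big)^2dx+\big(\chi\sqrt b\big)^2d(-x).$$
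Both summands have the required form, and their $C^1$ norms are bounded by a fixed multiple of $\|\lambda\|_{C^1}$.

Apply this to the increments of $\lambda_t$ along a subdivision of $[t_0,1]$, and add the resulting terms one at a time.
If the subdivision is fine enough, every partial sum is uniformly close to the compact family $\{\sigma_t\}_{t\in[t_0,1]}$ and is therefore symplectic.
This proves the claim.

\textbf{Step 3.}
Starting from $\phi_{t_0}\circ f$, apply Lemma \ref{lem:twist} once for each link of the chain.
Each application changes the embedding by an arbitrarily small amount in $C^{0,\alpha}$, and the last embedding induces $\sigma_1$.
Letting $t_0\to0$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Theorem \ref{thm:main}(b) shows that (a) implies (b).
Assume (b), and let $\sigma$ be an area form with $\int_S\sigma=\int_Sf^*\omega$.
The forms $\sigma_t=(1-t)f^*\omega+t\sigma$ are cohomologous, and they are positive for $t>0$.
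So Proposition \ref{prop:flex} gives (c) and (d).
Each of (c) and (d) implies (a).
\end{proof}

\begin{remark}
The exponent $\frac12$ cannot be raised.
Suppose that isosymplectic embeddings $f_k$ of $(S,\sigma)$ converge to a smooth map $f$ in $C^{0,\alpha}$ for some $\alpha>\frac12$.
By Young's inequality \cite{Young}, for each small loop $\gamma$ the integrals of a local primitive of $\omega$ along $f_k\circ\gamma$ converge to its integral along $f\circ\gamma$.
Hence $f^*\omega=\sigma$.
Thus the induced form survives in the limit above the exponent $\frac12$, while for surfaces only its sign and its total area survive below it.
\end{remark}

\section{Future Work}\label{sec:future}

The first question is whether Theorem \ref{thm:main} holds in the case described in Remark \ref{rem:scope}.
By Theorem \ref{thm:upper}, a counterexample would have $\h(f_k(S))\to0$.
We expect that the small spheres which this requires make no net contribution to the count of meridian disks.
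A proof might follow from a version for disks of the correspondence between absolute and relative invariants in \cite{HLR}.

One would also like a description of the closure in higher dimensions.
Proposition \ref{prop:flex} shows that a symplectic embedding $f$ is a limit of isosymplectic embeddings of $(S,\sigma)$ whenever $f^*\omega$ and $\sigma$ are joined by cohomologous symplectic forms.
We do not know whether the converse holds.

Finally, there is a gap between embeddings, for which the sign is preserved, and immersions, for which it is not.
It would be interesting to know how many negative double points a symplectic surface needs in order to come within a given distance of a reversed one.

\end{document}
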